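# Rational points on moduli spaces of vector bundles via Tamagawa numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a curve of genus at least two over a global function field. Let $N$ be the moduli space of stable bundles on $X$ of rank $r\ge3$, with fixed determinant of degree prime to $r$. We prove the conjecture of Manin and Peyre for $N$, with equidistribution, outside an explicit thin set. No hypothesis is made on the characteristic, on the size of the constant field, or on the reduction of $X$.

## 1. Introduction

Let $B$ be a smooth projective geometrically connected curve over $k=\mathbb F_q$, with function field $F$. Let $X$ be such a curve over $F$, of genus $g\ge2$. Fix $r$ and a line bundle $\Lambda$ on $X$ of degree prime to $r$. The stable bundles of rank $r$ and determinant $\Lambda$ form a smooth projective Fano variety $N$ over $F$.

For a curve over a *finite* field, bundles are counted by a Tamagawa number. Harder and Narasimhan [HN] used this to compute Betti numbers, and Behrend and Dhillon [BD] to count components of stacks of torsors. Gaitsgory and Lurie [GL] reversed the argument and proved Weil's conjecture. Over $F$ there are infinitely many bundles, and a Tamagawa number is again expected to count them.

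**Conjecture 1.1** (Manin, Peyre [FMT, Pe1]; see [LT] for function fields). *Outside a thin set, the number of rational points of given height on a Fano variety is asymptotically proportional to its Tamagawa number.*

Over function fields this is known for flag varieties [Pe2], for toric varieties [Bo], for hypersurfaces in many variables, and for some del Pezzo surfaces when $q$ is large [DLTT]. We prove it for $N$ in every rank $r\geq 3$. These varieties have Picard number one, index two and unbounded dimension. For them we know only of geometric work on spaces of rational curves, such as [Ca] in rank two.

A point of $N(F)$ spreads out to a bundle on a surface $S\to B$, and its height is essentially the second Chern class. The first step is therefore a Siegel formula on an arbitrary surface over $k$. For the plane and for ruled surfaces there are exact formulas [Yo, Mo], and the asymptotic shape is suggested by a conjecture of Coskun and Woolf [CW]. Our proof combines Fourier transform along extensions, as in [Lau], with O'Grady's elementary modifications [OG] and the Riemann hypothesis for curves.

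This count includes bundles with unstable fibres, and they must be sieved out. That is the main difficulty in higher rank. One point of $N(F)$ can have very many unstable models at a large place, and there are no lines along which to run Ekedahl's sieve [Ek]. Instead we place almost every bundle in a large family of Hecke modifications along a moving curve. Siegel's lemma then confines the bad members of each family to a hypersurface.

Section 3 states the results. Section 4 proves the main theorem, granting the mass formula and the sieve. These are proved in Sections 5 and 6. The sieve uses $r\ge3$, and we make no claim about $r=2$ or about number fields.

## 2. Notations and Conventions

$S$ is a smooth projective geometrically connected surface over $k$, with canonical class $K$. In §4 and §6 it is a regular model $\pi:S\to B$ of $X$, with fibres $S_v$. A *curve* in $S$ is any effective divisor.

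$H$ is very ample, $\Gamma\in|H|$ is smooth [Po], and $\lambda=(H^2)^{1/2}$. The *size* of a divisor is $|D|=D\cdot H/\lambda$. Stability on $S$ is slope stability for $H$.

For $E$ torsion free of rank $r$, write $c_1/r=\mu H/\lambda+\eta$ with $\eta\cdot H=0$, and put $|\eta|^2=-\eta^2$. Set
$$\Delta=2rc_2-(r-1)c_1^2,\qquad \mathfrak d=\chi(\mathcal O_S)-\chi(E,E)=\Delta-(r^2-1)\chi(\mathcal O_S),$$
$$x=\frac{r\mu^2}{2}-\frac{\Delta}{2r},\qquad \sigma=1+\mu^2+|\eta|^2+|\Delta|.$$
Then $\chi(E)=x-r|\eta|^2/2+O(\sqrt\sigma)$. We write $x^\pm=\max(\pm x,0)$.

The *mass* of a set of objects is $\sum1/|\mathrm{Aut}|$. An *oriented* sheaf comes with an isomorphism of its determinant with a fixed line bundle. On $S$, orienting multiplies masses by $q-1$, which we ignore in upper bounds.

Implied constants and the letter $c>0$ depend only on the fixed geometric data. We write $\delta\ll\delta'$ when $\delta$ is chosen small enough in terms of $\delta'$.

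We use four standard facts.

**(2.1)** Semistable sheaves satisfy $\Delta\ge-O(1)$, and those with given Chern classes are bounded. If $E,E'$ are semistable and $\mu(E')\le\mu(E)+O(1)$, then $\hom(E,E')=O(1)$. See [La1, La2].

**(2.2)** There are at most $q^{e^2/2+O(e+1)}$ curves of size at most $e$. Each has $O(e)$ components, $|\eta|=O(e)$, and $O(eq^i)$ points over $\mathbb F_{q^i}$.

**(2.3)** The subschemes supported at finitely many points of a subvariety $U\subset S$ have generating function $\prod_{j\ge1}Z(U,q^{j-1}t^j)$ [Gö]. Hence a curve of size $O(\mu)$ supports at most $q^{n+o(\mu^2)}$ subschemes of length $n=O(\mu^2)$.

**(2.4)** The extensions of $E'$ by $E$ have mass $q^{-\chi(E',E)+\hom(E,E'\otimes K)}/|\mathrm{Aut}E||\mathrm{Aut}E'|$. Consider sheaves whose Harder–Narasimhan factors $E_1,\dots,E_t$, in order of decreasing slope, lie in sets $\mathcal S_i$ with fixed Chern classes. By (2.1) they have mass
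$$O\Big(q^{\Delta+I}\prod q^{-\Delta_i}\operatorname{mass}\mathcal S_i\Big),\qquad I=\sum_{i<j}\chi(E_i,E_j).$$
With $\xi=c_1(E_j)/r_j-c_1(E_i)/r_i$ we have
$$\chi(E_i,E_j)=\tfrac12r_ir_j\,\xi(\xi-K)-\frac{r_j\Delta_i}{2r_i}-\frac{r_i\Delta_j}{2r_j}+O(1).$$

## 3. The Main Results

The Picard group of $N$ is generated by a line bundle $\Theta$ with $\Theta^2=\omega_N^{-1}$ [Ra, Ho]. Fix an adelic metric on $\Theta$ with values in $q_v^{\mathbb Z}$. It defines a logarithmic height $h:N(F)\to\mathbb Z$ and local measures $\tau_v$ on $N(F_v)$. The *Tamagawa measure* is
$$\tau=q^{(1-g_B)\dim N}\,\zeta_B^*(1)\prod_v(1-q_v^{-1})\tau_v,\qquad \zeta_B^*(1)=\lim_{s\to1}(1-q^{1-s})\zeta_B(s).$$

There is a universal bundle, so $N(F)$ is the set of stable bundles on $X$ with determinant $\Lambda$. Call a bundle $V$ on $X$ *admissible* if $\chi(V',V/V')>0$ for every proper nonzero subbundle $V'$ defined over $F$. Admissible bundles of degree prime to $r$ are stable. Let $\mathcal T\subset N(F)$ be the set of points that are not admissible.

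**Theorem 3.1.** *Let $r\ge3$. The set $\mathcal T$ is thin, and for every compact open $\Omega\subset N(\mathbb A_F)$,*
$$\#\{z\in N(F)\setminus\mathcal T:\ z\in\Omega,\ h(z)=n\}=\big(\tau(\Omega)+o(1)\big)\,q^{2n}\qquad(n\to\infty).$$

The proof rests on two results. For a curve $C\subset S$, let $\mathbb P_C$ be the probability measure proportional to mass on the oriented rank $r$ bundles on $C$. Put $\zeta_S^*(2)=\lim_{s\to2}(1-q^{2-s})\zeta_S(s)$.

**Theorem 3.2.** *Let $S$ be any surface as in §2. Semistable torsion free sheaves of given rank, determinant and discriminant have mass $O(q^\Delta)$. For $r\ge2$ there is $\delta>0$ such that, if $|C|\le\delta\sqrt\Delta$ and $|\phi|\le1$,*
$$q^{-\mathfrak d}\sum_E\frac{\phi(E|_C)}{|\mathrm{Aut}\,E|}=\zeta_S^*(2)\prod_{i=3}^r\zeta_S(i)\int\phi\,d\mathbb P_C+O(q^{-\delta\Delta}).$$
*The sum is over oriented semistable bundles of rank $r$ with the given determinant and discriminant.*

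**Theorem 3.3.** *Let $r\ge3$, and fix a determinant extending $\Lambda$. The semistable bundles on $S$ that are unstable on some fibre $S_v$ with $\deg v>\Delta^{2/5}$ have mass $o(q^\Delta)$.*

## 4. The Proof

### 4.1. Siegel's formula on curves

**Lemma 4.1.** *The oriented bundles on a curve $C$ have mass $q^{-(r^2-1)\chi(\mathcal O_C)}\prod_{i=2}^r\zeta_C(i)$. The measures $\mathbb P_C$ are compatible with restriction. Restrictions to curves with no common component are independent.*

*Proof.* For smooth $C$ this is Siegel's formula, that is, $\tau(\mathrm{SL}_r)=1$ [We, HN].

For a finite $k$-algebra $A$ we have $|\mathrm{SL}_r(A)|=|A|^{r^2-1}\prod_{\mathfrak m}\prod_{i=2}^r(1-q_{\mathfrak m}^{-i})$. Gluing along the conductor gives the formula for integral curves. Gluing along the intersection handles a union of curves with no common component, and gives independence. Finally, the lifts of any bundle across a square zero ideal $\mathcal I$ have mass $q^{-(r^2-1)\chi(\mathcal I)}$. Now add prime components one at a time. ∎

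Siegel's formula and the count of extensions show that, on a smooth fibre $S_v$, the mean number of subbundles $V'$ of given rank and degree is $O(q_v^{\chi(V',V/V')})$. Hence, for $r\ge3$,
$$\mathbb P_{S_v}(\text{unstable})=O(q_v^{-3}).\tag{4.1}$$

Call $\chi(V',V/V')$ the *index* of the subbundle $V'$, and also of the quotient $V/V'$.

**Lemma 4.2.** *Let $Y$ be smooth and geometrically connected, and let $r\ge3$. For each possible index $\iota$, the number of line subbundles of index $\iota$ has mean $\vartheta_Yq^\iota$, where*
$$\vartheta_Y=\frac{|\mathrm{Pic}^0Y|\,q^{1-g_Y}}{(q-1)\zeta_Y(r)}.$$
*The same holds for line quotients. If the bundles are trivialised along a finite subscheme, the mean is shared equally among the possible fibres of the subbundle there. Each of these counts has variance at most its mean.*

*Proof.* Siegel's mean value theorem [We] says that, for $j<r$, the mean of a sum over linearly independent $j$-tuples of rational vectors is the adelic integral. Apply it with $j=1,2$ to the nowhere vanishing sections of $V\otimes Q^{-1}$, and sum over line bundles $Q$. Distinct subbundles give independent vectors. ∎

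### 4.2. Admissible bundles

Call a bundle on $S$ admissible if its generic fibre is. Extend $\Lambda$ to $S$, and consider determinants $\Lambda\otimes\pi^*M$. Up to twisting by $\pi^*\mathrm{Pic}\,B$ there are finitely many of them.

**Lemma 4.3.** *The admissible bundles that are not semistable have mass $o(q^\Delta)$. Hence all admissible bundles have mass $O(q^\Delta)$.*

*Proof.* Let $f$ be the fibre class. For a class $\xi$ put $\alpha=\xi\cdot f$ and $\beta=\xi\cdot H$, and let $\xi_\perp$ be its component orthogonal to $f$ and $H$. Since $K\cdot f=2g-2$,
$$\tfrac12\xi(\xi-K)=\frac{\beta(\alpha+1-g)}{H\cdot f}-\mathcal Q(\alpha,\xi_\perp)+O(|\alpha|+|\xi_\perp|),$$
with $\mathcal Q$ positive definite.

Let $\alpha_i,\beta_i$ be the coordinates of $c_1(E_i)/r_i$ for the Harder–Narasimhan factors. Summation by parts and admissibility give
$$\sum_{i<j}r_ir_j(\beta_j-\beta_i)(\alpha_j-\alpha_i+1-g)=-\sum_l(\beta_l-\beta_{l+1})\,\chi_X(E_{\le l},E_{>l})\le-(\beta_1-\beta_t).$$
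So in (2.4) we have $I\le O(1)-c\big(\sum|\Delta_i|+\sum\|\xi\|\big)$. By Theorem 3.2 the factors $q^{-\Delta_i}\operatorname{mass}\mathcal S_i$ are bounded. The sum of $q^I$ over all Harder–Narasimhan types therefore converges, and the part belonging to a given $\Delta$ tends to zero. ∎

**Lemma 4.4.** *The set $\mathcal T$ is thin. The semistable bundles that are not admissible have mass $o(q^\Delta)$.*

*Proof.* The pairs $V'\subset V$, with $V\in N$ and $V'$ of given rank and degree, form a geometrically irreducible variety of dimension $\dim N+\chi(V',V/V')$, or the empty set. By stability, only finitely many of these varieties have index $\le0$.

If one of them dominates $N$, it is generically finite over $N$. It also dominates a component of $\mathrm{Pic}\,X$, through $\det V'$. Since $N$ is geometrically unirational, the separable degree over $N$ exceeds one. So $\mathcal T$ is thin.

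Fix the rank of $V'$. By Lang–Weil and Chebotarev, as in [Se, §3.6], and by (4.1), there are infinitely many $v$ at which a subsheaf of this rank with $\chi\le0$ exists with probability at most $1-c$. Such subsheaves specialise from $X$ to $S_v$. Apply Theorem 3.2 to any number of these fibres. ∎

### 4.3. The local measures

A *model* of $z\in N(F_v)$ is a bundle on $S_{\mathcal O_v}$ with determinant $\Lambda$ and generic fibre $z$. Models exist: extend $z$ reflexively, and correct the determinant by elementary modifications along components of $S_v$.

The stack $\mathcal M\to B$ of oriented bundles on the fibres is smooth of relative dimension $\dim N$. A model defines a lattice in $\omega_N^{-1}|_z$, namely the determinant of the tangent complex of $\mathcal M$.

**Lemma 4.5.** *Fix a model $E_0$ and let $\ell$ be large. The models isomorphic to $E_0$ on $\ell S_v$, compatibly with orientations up to $\mathcal O_v^\times$, correspond bijectively to a compact open $\Omega_v\subset N(F_v)$. Let $p_v$ be the probability of this condition, and let $\tau_v'$ be the measure defined by the lattices of these models. Then*
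$$\tau'_v(\Omega_v)=p_v\prod_{i=2}^r\zeta_{S_v}(i).$$
*For smooth $S_v$ the same holds for the models with stable reduction and $\Omega_v=N(F_v)$.*

*Proof.* Suppose that two models close to $E_0$ have isomorphic generic fibres, and scale the isomorphism to be integral and primitive. As $\ell\to\infty$, such maps accumulate at primitive endomorphisms of $E_0$, which are units. So for large $\ell$ the models are isomorphic.

Rescaling orientations exhibits $\mathcal M$ as a $\mathbb G_m$-torsor over a stack that is locally $[T/\mathrm{GL}_a]$ with $T$ smooth. The stable part of $T_F$ is a $\mathrm{PGL}_a$-torsor over $N$, so $\Omega_v$ is open.

By Lemma 4.1, the right hand side is $q_v^{-\ell\dim N}$ times the mass of our condition in $\mathcal M(\mathcal O_v/\mathfrak m^\ell)$. This equals the volume of the corresponding subset of $T(\mathcal O_v)$, multiplied by $(1-q_v^{-1})/\mathrm{vol}\,\mathrm{GL}_a(\mathcal O_v)$. The fibres of that subset over $\Omega_v$ are $\mathrm{PGL}_a(\mathcal O_v)$-orbits, and Fubini's theorem gives the formula.

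The last assertion follows from the properness of the relative moduli space. ∎

### 4.4. The Proof of the Main Theorem

Choose a finite set $\Sigma$ of places outside which $S_v$ is smooth, the metric comes from the relative moduli space, and $\Omega$ imposes no condition. We may subdivide $\Omega$. So assume $\Omega=\prod\Omega_v$, where each $\Omega_v$ with $v\in\Sigma$ is as in Lemma 4.5, with the given metric on $\omega_N^{-1}$ equal to $q_v^{-e_v}$ times the lattice metric. Put $e=\sum e_v\deg v$.

Glue the chosen models at $\Sigma$ to the models with stable reduction elsewhere. A point $z\in\Omega\cap N(F)$ gives a bundle $E$ on $S$ with determinant $\Lambda\otimes\pi^*M$, unique up to $\pi^*\mathrm{Pic}\,B$. The pullback to $B$ of the tangent complex of $\mathcal M$ has rank $\dim N$ and Euler characteristic $\mathfrak d$. By Riemann–Roch,
$$\mathfrak d=2h(z)-e+(1-g_B)\dim N.\tag{4.2}$$

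Since $(r-1)\deg\Lambda$ is prime to $r$, the discriminant takes all values of one parity, and each value determines $\deg M$ modulo $r$. There are $|\mathrm{Pic}(B)[r]|$ classes in $\mathrm{Pic}(B)/r$ of that degree. After choosing representatives $M$, each $z$ occurs $|\mathrm{Pic}(B)[r]|$ times. Each $E$ has oriented mass one.

So the number we want is the average, over these finitely many $M$, of the oriented mass of the admissible bundles that satisfy the conditions at $\Sigma$ and have stable fibres elsewhere. By Lemmas 4.3 and 4.4 we may replace "admissible" by "semistable".

Impose the conditions at places of degree at most $y$ by Theorem 3.2. By (4.1) and the same theorem, the places with $y<\deg v\le\Delta^{2/5}$ remove mass $O(q^{\Delta-y})+o(q^\Delta)$. By Theorem 3.3 the remaining places remove $o(q^\Delta)$. Letting $y\to\infty$, the mass is asymptotic to
$$q^{\mathfrak d}\,\zeta_S^*(2)\prod_{i=3}^r\zeta_S(i)\prod_vp_v.$$

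We have $\zeta_S^*(2)=\zeta_B^*(1)\prod_v(1-q_v^{-1})\zeta_{S_v}(2)$ and $\tau_v=q_v^{-e_v}\tau_v'$. By Lemma 4.5 and (4.2), the displayed quantity is $\tau(\Omega)q^{2h}$. It is positive, so every large $\mathfrak d$ of the right parity occurs, and hence so does every large $h$. This proves Theorem 3.1. ∎

## 5. The mass formula on a surface

In this section sheaves are torsion free. A section $s$ of $E$ is *saturated* if $G=E/s\mathcal O$ is torsion free. We say that we are *in the range $\delta$* if $\mu$ is large, $|\eta|\le\delta\mu$ and $|x|\le\delta\mu^2$.

### 5.1. Upper bounds

Suppose that the Harder–Narasimhan slopes are $O(\sqrt\sigma)$. Then there are $\sigma^{O(1)}$ types, and (2.4) gives
$$I=rx-\sum r_ix_i-\sum_{i<j}r_ir_j\mu_i\mu_j+O(\sqrt\sigma),\qquad \sum x_i\ge x.\tag{5.1}$$
Call $i$ *positive* if $x_i\ge0$, and *negative* otherwise. Since $x_i\le r_i\mu_i^2/2+O(1)$, for bounded $a_j\ge0$ we have
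$$\sum a_jx_j^-\le\Big(\sum_{j\text{ neg}}a_j\Big)\Big(\sum_{i\text{ pos}}\frac{r_i\mu_i^2}2-x\Big)+O(1).\tag{5.2}$$

**Lemma 5.1.** *Fix the rank, determinant and discriminant, and weight sums by mass.*

*(a) The semistable sheaves have mass at most $q^{\Delta+o(\sigma)}$.*

*(b) Over semistable sheaves, $\sum(q^{h^0}-1)\le q^{\Delta+\max(x,rx)+o(\sigma)}$.*

*(c) Over sheaves with $\mu_{\max}\le2\mu_{\min}+O(1)$, $\sum q^{h^0}\le q^{\Delta+rx^++o(\sigma)}$.*

*Proof.* In rank one, (a) and (b) follow from (2.2) and (2.3).

Parts (a) and (b) in ranks at most $r$ imply (c) in rank $r$. Indeed, by (5.1) the exponent beyond $\Delta$ is
$$I+\sum r_ix_i^+=rx+\sum r_ix_i^--\sum_{i<j}r_ir_j\mu_i\mu_j+O(\sqrt\sigma).\tag{5.3}$$
By (5.2) and $\mu_i/2\le\mu_j+O(1)$, this is at most $rx^++O(\sqrt\sigma)$.

Now assume (c) in rank $r-1$. If $E$ is semistable and $s$ is saturated, the slopes of $G$ lie in $[\mu,2\mu]$. The pairs $(E,s)$ have mass at most $q^{-\chi(G,\mathcal O)}\sum_Gq^{h^0(G\otimes K)}$. Up to $O(\sqrt\sigma)$,
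$$\chi(G,\mathcal O)=\chi(E),\qquad\Delta(G)=\Delta+2\chi(E),\qquad(r-1)x(G)=rx-\chi(E).$$
So the exponent is at most $\Delta+\max(\chi(E),rx)+o(\sigma)$, and this gives (b) for saturated sections.

Any other section is saturated in $E(-D)$ for a curve $D$ of size $e\le\mu$. This twist lowers $x$ by $r(\mu e-e^2/2)$. By (2.2), such sections contribute at most
$$q^{\Delta+\max(x,rx)-(r-1)\mu e/2+o(\sigma)}.\tag{5.4}$$
This proves (b). For (a), twist so that $\mu>0$, $|\eta|=O(1)$ and $1\le\chi(E)=O(\sqrt\sigma)$, and apply (b). ∎

**Lemma 5.2.** *Let $r\ge2$. In a small enough range, the following saturated pairs $(E,s)$ have mass at most $q^{\Delta-c\mu^2}$:*

*(a) those with $E$ semistable and $G$ unstable;*

*(b) those with $G$ semistable, $E$ unstable and $\mu_{\min}(E)\ge\mu/10$.*

*Proof.* We omit errors $O(\delta\mu^2)$, where $\delta$ is the range.

(a) By (5.3) for $G$, the exponent beyond $\Delta$ is $\sum r_ix_i^--\sum r_ir_j\mu_i\mu_j$, with $\mu\le\mu_i\le2\mu$. If two indices have the same sign, their term in the second sum is not needed to cancel (5.2), and it saves $\mu^2$.

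Otherwise there are just two factors $G_+$ and $G_-$. Then $x_-^-\le\chi(G_+)$, so the exponent is at most $r_-(\chi(G_+)-r_+\mu_+\mu_-)$. If $\mu_+\le3\mu_-/2$, this is at most $-\mu^2/4$. If not, $G_+$ is a subsheaf of rank one. Its preimage in $E$ has rank two and slopes in $[\mu/2,\mu]$. So $\chi(G_+)\le\mu^2$ by (2.1), and the exponent is at most $-\mu^2/2$.

(b) Put $\mu'=\mu(G)=r\mu/(r-1)$. The section has nonzero image in the last factor $E_t$, since $G$ has no quotient of slope below $\mu'$. So $E_1$ embeds in $G$, and $\mu_i\le\mu'$ for all $i$. From $\sum r_i(\mu'-\mu_i)=\mu'$ we get $\mu_j\ge\mu'/2$ for $j<t$, and $r_t\mu_t\ge(r_t-1)\mu'$.

There are at most $(q^{h^0(E_t)}-1)\prod_{i<t}q^{h^0(E_i)}$ choices for $s$. By Lemma 5.1 the exponent is $\sum a_jx_j^--\sum r_ir_j\mu_i\mu_j$, where $a_j=r_j$ for $j<t$ and $a_t=r_t-1$.

Apply (5.2). A positive $i$ and a negative $j$ contribute $r_i\mu_i(a_j\mu_i/2-r_j\mu_j)\le0$. Whatever its signs, the pair $\{1,t\}$ contributes at most $-\mu_1\mu_t/2\le-\mu^2/20$. ∎

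### 5.2. Regular sheaves

Let $r\ge2$, fix a small $\delta_0$, and put $d=\lfloor\delta_0\mu\rfloor$. Divide slopes on hyperplane sections by $\lambda$.

Put $E^0=E$ and $E^{i+1}=\ker(E^i\to Q_i)$, where $Q_i$ is the last Harder–Narasimhan factor of $E^i|_\Gamma$ modulo torsion. Call $E$ *irregular* if $Q_0,\dots,Q_{d-1}$ all have slope at most $\mu/10$, and *regular* otherwise. This depends only on $E|_{d\Gamma}$.

If $E$ is regular, then $E$ and its restriction to a general hyperplane section both have $\mu_{\min}>\mu/10$. Indeed, a quotient of slope at most $\mu/10$ would induce one for each $E^i$, and this would specialise to $\Gamma$.

**Lemma 5.3.** *If $\sigma=O(\mu^2)$, then over irregular semistable sheaves*
$$\sum q^{h^0}\le q^{\Delta+rx^+-d\mu+o(\mu^2)}.$$

*Proof.* Let $Q=Q_i$ have rank $\rho$ and slope $\theta$, and put $\gamma=\rho\lambda(\mu(E^i)-\theta)$. Up to $O(1)$, passing to $E^{i+1}$ lowers $\Delta$ by $2r\gamma$, lowers $x$ by $\rho\lambda\theta$, and lowers $h^0$ by at most $\rho\lambda\theta^+$.

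The sheaf $E^i$ is recovered from the subsheaf $Q\subset E^{i+1}(\Gamma)|_\Gamma$. The quotient is $R(\Gamma)$, where $R=\ker(E^i|_\Gamma\to Q)$ has slopes above $\theta$. There are $O(1)$ isomorphism classes of $Q$, and $\hom(Q,R(\Gamma))\le r\gamma+O(1)$. So there are $O(q^{r\gamma})$ choices.

Apply Lemma 5.1(c) to $E^d$. Each step gains at least
$$r\gamma-\rho\lambda\theta^+-r\rho\lambda\theta^-=\rho\lambda\big(r\mu(E^i)-(r+1)\theta^+\big)\ge\mu.$$
There are only $\mu^{O(d)}$ sequences of numerical types. ∎

**Lemma 5.4.** *Let $E$ be regular, put $h_i=h^1(E(-iH))$, and let $j\le c\mu$.*

*(a) We have $h_j\ge h_0$. If $h_0>0$, then $h_j\ge h_0+j$.*

*(b) If $1\le J\le j/8$ and $h_j<h_0+jJ$, then $H^1(E)^*$ is killed by the equation of a curve in $|2JH|$.*

*Proof.* Work over $\bar k$ with the graded module $\mathcal N_i=H^1(E(-iH))^*$, for $i\le j$. Let $y_0$ be a general linear form, and let $V$ be the restriction of $E$ to $y_0=0$. By regularity $y_0$ is injective, and $U_i=\mathcal N_i/y_0\mathcal N_{i-1}$ embeds in $H^0(V((1-i)H))^*$.

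The kernel of another linear form $y_1$ on $U_i$ consists of functionals supported on $y_1=0$. It has dimension $O(1)$. By regularity, the kernels of $c'\mu$ general forms are independent, for a fixed $c'>0$. So a general $y_1$ is injective on $U_i$ whenever $\dim U_i<c'\mu$.

Descending induction now shows the following. If $\dim U_{i_1}\le c'\mu/2$, then $y_1:U_i\to U_{i+1}$ is injective for all $i<i_1$. In particular, $U_{i_1}=0$ with $i_1>0$ forces $\mathcal N_0=0$. This gives (a).

In (b) there is $i_1\in[j/2,j]$ with $\dim U_{i_1}\le2J$. In degrees at most $i_1$, the module is then free over $\bar k[y_0,y_1]$, of rank at most $2J$. So for some $i_0\in[0,2J]$ there is no generator in degree $i_0+1$.

A third general form $y_2$ therefore acts by a homogeneous matrix on the free module spanned by the generators of degree at most $i_0$. Its characteristic polynomial is a nonzero form of degree at most $2J$ that kills $\mathcal N_0$. Being killed by a nonzero form of given degree is a linear condition, so it descends to $k$. ∎

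Suppose $0\le x\le c\mu^2$, and choose $j$ with $0\le x(E(-jH))=O(\mu)$. Then Lemma 5.1 gives
$$\sum_{E\text{ semistable}}q^{h_j}\le q^{\Delta+r|\eta|^2/2+o(\mu^2)}.\tag{5.5}$$

### 5.3. Poisson summation

Sheaves are now oriented, and $n=c_2$. A *weight of level $C$* is a function, bounded by $1$, of the restriction to $C$ of $E$ or of $(E,s)$. Summing over semistable sheaves, put
$$a_n(\phi)=q^{-\mathfrak d}\sum_E\frac{\phi(E)}{|\mathrm{Aut}E|},\qquad b_n(\Phi)=q^{-\mathfrak d-\chi(E)}\sum_E\sum_{s\ne0}\frac{\Phi(E,s)}{|\mathrm{Aut}E|}.$$
Let $b'_n$ be the part of $b_n$ coming from saturated sections.

Let $\Phi'$ be $\Phi$ times the indicator function of regularity. It has level $C'=C+d\Gamma$. Let $\Phi^\flat(G)$ be its mean over the extensions in $\mathrm{Ext}^1(G,\mathcal O_{C'})$.

**Proposition 5.5.** *For each $r$ there is $\delta>0$ such that the following hold.*

*$(A_r)$ If $\Delta$ is large and $|C|\le\delta\sqrt\Delta$, then $|a_n(\phi)-a_{n-1}(\phi)|\le q^{-\delta\Delta}$.*

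*$(B_r)$ If $r\ge2$, then in the range $\delta$, for $|C|\le\delta\mu$, we have $b_n(\Phi)=O(1)$ and*
$$|b_n(\Phi)-b_{n-1}(\Phi)|\le q^{-\delta\mu^2},\qquad b_n'(\Phi)=a_n(\Phi^\flat)+O(q^{-\delta\mu^2}).$$

Note that $(A_r)$ implies $a_n(1)=O(1)$, since there are finitely many determinants up to twist.

For $(A_1)$, write $E=I_Z\otimes L$. The weight depends only on the part of $Z$ supported on $C$. By (2.3), $(1-q^2t)$ times the generating function is holomorphic for $|t|\le q^{-7/4}$, and is bounded there by $e^{O(|C|+1)}$. This gives $(A_1)$.

For the induction, fix a nontrivial character $\psi$ of $k$. The group $\mathrm{Ext}^1(G,\mathcal O_{C'})$ is dual to $H^0(C',G\otimes K(C'))$. For $t\in H^0(S,G\otimes K(C'))$ put
$$W(G,t)=\operatorname*{mean}_{e\in\mathrm{Ext}^1(G,\mathcal O_{C'})}\Phi'(e)\,\psi\langle t,e\rangle.$$
This is a weight of level $C'$.

A class $e$ lifts to $\mathrm{Ext}^1(G,\mathcal O)$ exactly when it is orthogonal to all $t$. Also $\mathrm{Ext}^2(G,\mathcal O_{C'})=0$. So, if $\mathrm{Hom}(G,\mathcal O)=0$,
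$$\sum_{e\in\mathrm{Ext}^1(G,\mathcal O)}\Phi'(e)=q^{-\chi(G,\mathcal O)}\sum_tW(G,t).\tag{5.6}$$

Work in a range $\delta_1\ll\delta_0$. By Lemma 5.3 we may replace $\Phi$ by $\Phi'$ in $b'_n$. By Lemma 5.2 we may then sum over all extensions of semistable $G$. Since $\mathfrak d(E)=\mathfrak d(G)-\chi(G,\mathcal O)-\chi(E)$, we obtain
$$b'_n(\Phi')=a_n(\Phi^\flat)+\mathcal W_n+O(q^{-c\mu^2}),\qquad\mathcal W_n=q^{-\mathfrak d(G)}\sum_G\sum_{t\ne0}\frac{W(G,t)}{|\mathrm{Aut}\,G|}.\tag{5.7}$$
We must show that $\mathcal W_n$ is exponentially small.

### 5.4. Rank two

**Lemma 5.6.** *If $r=2$ and $\delta_0$ is small, then $\mathcal W_n=O(q^{-c\mu^2})$.*

*Proof.* Here $G=I_Z\otimes L$ with $L=\det E$, and $\mathfrak d(G)=2n$. A section $t$ defines a curve $D_t\in|L+K+C'|$ containing $Z$. There are $q^{n+O(\delta_0\mu^2)}$ sections, and $n=2\mu^2+O(\delta_0\mu^2)$. We must save $q^{c\mu^2}$ on $q^{2n}$. The weight $W(Z,t)$ makes sense for $Z$ of any length, and depends only on $t$ and the part of $Z$ supported on $C'$.

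*A vanishing statement.* Suppose that $Z$ lies on a curve $Y$ of size at most $c_0\mu$, with $c_0$ small. Then $H^1(L^{-1}(Y))=0$ by Fujita vanishing. So every extension contains $L(-Y)$ and is irregular. By (5.6),
$$\sum_{t:\,Z\subset D_t}W(Z,t)=0,\tag{5.8}$$
where $t=0$ is included. We shall reduce the whole sum to such schemes.

Choose $\delta_0\ll\varepsilon_3\ll\varepsilon_2\ll\varepsilon_1\ll c_0$, and put $k_0=\lfloor\varepsilon_1\mu^2\rfloor$. Call a finite scheme *flat* if it lies on a curve of size at most $\varepsilon_2\mu$. A scheme that is not flat imposes at least $\varepsilon_2^2\mu^2/3$ conditions on $t$.

*Reducible curves.* Call $t\neq0$ *good* if $D_t$ has a geometrically integral component $D'$ with $|D_t-D'|\le\varepsilon_3\mu$. Any other $D_t$ is a sum of two large curves, or has a large component that splits over an extension of $k$. By (2.2), applied also over extensions of $k$, these form a proportion $q^{-c\varepsilon_3\mu^2}$. They are negligible by (2.3).

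For good $t$, let $Y(t)$ be the reduced sum of the components of $D_t-D'$ not in $C'$. Write $Z=Z_1\sqcup Z_2$, where $Z_1$ is the part supported on $C'\cup Y(t)$. Terms with $Z_1$ not flat are negligible. Indeed, there are $q^{O(\varepsilon_3^2\mu^2)}$ choices for $Y(t)$, there are $q^{n+o(\mu^2)}$ for $Z_1$ and $Z_2$ together by (2.3), and $Z_1$ imposes many conditions on $t$.

*The Riemann hypothesis.* Let $\nu_l$ be the number of subschemes of length $l$ of $D'\setminus(C'\cup Y(t))$. We claim that, on average over good $t$,
$$|\nu_l-q^{l-k_0}\nu_{k_0}|\le q^{l-c\mu^2}\qquad(k_0\le l\le n).\tag{5.9}$$

The smooth part $U$ of this open curve satisfies
$$|U(\mathbb F_{q^i})|=q^i+O(\min(\mu q^i,\mu^2q^{i/2})),$$
by (2.2) and Weil's bound. So $(1-qu)Z(U,u)$ is at most $q^{o(\mu^2)}$ for $|u|\le q^{-2/3}$. The coefficients of $Z(U,u)$ are therefore $\varrho q^l+O(q^{2l/3+o(\mu^2)})$, with $|\varrho|\le q^{o(\mu^2)}$.

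By (2.3), it remains to consider subschemes supported at singular points of $D'$, of length $l\in[k_0/2,n]$. We show that on average they number at most $q^{l-c\mu^2}$. Fix an integer $m_0$, large in terms of $\varepsilon_2$. Split such a scheme into the part where the local length is less than $m_0$, and the rest.

- There are $o(\mu^2)$ singular closed points. At a point $z$ there are $O(q_z^{i-1})$ subschemes of local length $i<m_0$. So if the first part has length at least $l/2$, we save $q^{l/2m_0-o(\mu^2)}$.
- Otherwise the second part has length $l'\ge k_0/4$. It is not flat, since $D'$ meets a curve of size $\varepsilon_2\mu$ in length $O(\varepsilon_2\mu^2)$. By (2.3), $S$ has only $O(q^{l'+2l'/m_0})$ schemes of this kind. Each imposes $\varepsilon_2^2\mu^2/3$ conditions on $t$, which gives the saving.

This proves (5.9).

*Conclusion.* For a reduced curve $Y$, split $Z$ as above using $C'\cup Y$. Put $\omega_Y(Z)=0$ unless $Z_1$ is flat. If it is flat, put
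$$\omega_Y(Z)=\begin{cases}1&\text{if } Z\text{ has length }n\text{ and }Z_2\text{ has length}\le k_0,\\ q^{\,n-\mathrm{length}\,Z}&\text{if } Z\text{ has length}<n\text{ and }Z_2\text{ has length }k_0,\\0&\text{otherwise.}\end{cases}$$
By (5.9), the sum over $Z$ for a good $t$ may be replaced by $\sum_{Z\subset D_t}\omega_{Y(t)}(Z)W(Z,t)$. By inclusion and exclusion this equals
$$\sum_{Y+Y'\le D_t}(-1)^{\#Y'}\sum_{Z\subset D_t}\omega_Y(Z)W(Z,t).$$
Here $Y+Y'$ is reduced, has size at most $\varepsilon_3\mu$ and has no component in $C'$, and $\#Y'$ counts components.

This expression is at most $q^{n+o(\mu^2)}$ for every $t\ne0$, and at most $q^{n+2k_0}$ for $t=0$. So we may sum it over all $t$.

Fix $Y,Y'$ and $Z$. Add to $Z$ so many points of $(Y+Y')\setminus C'$ that a section vanishing at them vanishes on $Y+Y'$. This does not change $W$. The enlarged scheme lies on a curve of size $O(\sqrt{\varepsilon_1}\mu)\le c_0\mu$. So the sum over $t$ vanishes by (5.8). ∎

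### 5.5. The induction

*Proof of $(B_r)$.* Assume the proposition in rank $r-1$, and take $\delta_0$ small in terms of its constant.

For $r\ge3$ we have $\mathcal W_n=q^{\chi'}b_n(W)$, where $b_n$ now refers to $G\otimes K(C')$ and $\chi'=\chi(G\otimes K(C'))=O(\delta_0\mu^2)$. By $(B_{r-1})$, throughout the range $\delta_1$,
$$\mathcal W_n=\beta q^{-n}+O(q^{-c\mu^2})$$
with $\beta$ independent of $n$.

At the end of the range where $x\approx\delta_1\mu^2$, Lemma 5.4(a) and (5.5) bound $b'_n(\Phi')$ by $q^{r\delta_1^2\mu^2}$. By (5.7), $\beta q^{-n}$ obeys essentially the same bound there. It is therefore exponentially small in the range $\delta_1/2$. For $r=2$ we have Lemma 5.6 instead.

So in all cases $b'_n(\Phi)=a_n(\Phi^\flat)$ up to an exponentially small error. By $(A_{r-1})$, $b'_n$ is bounded and has exponentially small differences.

Finally, $b_n$ is the sum over curves $D$ of $q^{\chi(E(-D))-\chi(E)}$ times a sum $b'_n$ for $E(-D)$. Take $\delta\ll\delta_2\ll\delta_1$. Terms with $|D|>\delta_2\mu$ are negligible in the range $\delta$, by (5.4). The other coefficients are independent of $n$ and at most $q^{-\mu|D|}$, so their sum is bounded. ∎

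*Proof of $(A_r)$.* Let $\delta$ be as in $(B_r)$. Twist so that $|\eta|=O(1)$ and $x\approx\delta\mu^2/2$. Then $\Delta\asymp\mu^2$. Take $j\asymp\delta\mu$ as in (5.5), and $J=\lfloor\varepsilon\mu\rfloor$ with $\varepsilon\ll\delta$.

Call $E$ *tame* if it is regular and $H^1(E)^*$ is killed by a curve of size at most $2J\lambda$. By Lemmas 5.3 and 5.4(b) and (5.5),
$$\sum_{E\text{ not tame}}q^{h^1(E)}\le q^{\Delta-jJ+o(\mu^2)}.\tag{5.10}$$

For such small curves $D$, the subspace of $H^1(E)^*$ killed by $D$ is $\mathcal N_D=H^1(E|_D)^*$. The map $E(-D)\oplus E(-D')\to E(-\gcd(D,D'))$ has finite cokernel, and its kernel has no $H^2$. So it is onto on $H^1$, and $\mathcal N_D\cap \mathcal N_{D'}=\mathcal N_{\gcd(D,D')}$.

Hence a tame $E$ has a least curve $D_E$ killing $H^1(E)^*$, and $h^1(E|_D)$ depends only on $\gcd(D,D_E)$. Put
$$w(E)=\sum_{|D|\le2J\lambda}\ \sum_{D'\le D}\text{Möb}(D-D')\,q^{-h^1(E|_{D'})}.$$
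For tame $E$ the inner sum vanishes unless $D\le D_E$. Thus $w(E)=q^{-h^1(E)}$, that is, $w(E)q^{h^0(E)}=q^{\chi(E)}$.

The function $w$ is a sum of $q^{O(J^2)}$ weights of level $O(J)$. By (5.10),
$$a_n(\phi)=b_n(\phi w)+O\big(q^{O(J^2)}(q^{-jJ}+q^{-\chi(E)})\big).$$
Apply $(B_r)$ to each of the weights, and decrease $\delta$. ∎

### 5.6. The constant

By $(A_r)$, $a_n(\phi)$ converges to $\int\phi\,d\mathbf m_r$ for a finite measure $\mathbf m_r$, uniformly in $\phi$ and with exponentially small error. By Lemma 4.1 we may assume $C\supset\Gamma$. Put $U=S\setminus C$.

**Lemma 5.7.** *For an oriented bundle $V$ on $C$,*
$$\mathbf m_r(V)=\kappa\,\frac{q^{(r^2-1)\chi(\mathcal O_C)}}{|\mathrm{Aut}\,V|},\qquad\kappa=\zeta_U^*(2)\prod_{i\ge3}\zeta_U(i).$$

*Proof.* For $r=1$ this is (2.3). Let $r\ge2$, and twist as in the proof of $(A_r)$, so that $\mu\to\infty$ with $n$. Let $\Phi$ be the indicator function of the pairs with $E|_C\cong V$ and $s$ nowhere zero on $C$. These sheaves are regular and these sections are saturated. The proportion $p$ of nowhere vanishing sections of $V$ tends to $\zeta_C(r)^{-1}>0$, by Riemann–Roch and the usual sieve.

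By Lemma 5.4(a), and the bound $b_n(1)=O(1)$ at a twist lower by $j\asymp\mu$, the sheaves with $h^1(E(-C))\ne0$ contribute $O(q^{-j})$ to $b_n(\Phi)$ and to $a_n(1_V)$. For the other sheaves, $H^0(E)\to H^0(V)$ is onto and $h^1(E)=0$. So $b_n(\Phi)=p\,\mathbf m_r(V)+o(1)$.

On the other hand, $b_n(\Phi)=\int\Phi^\flat d\mathbf m_{r-1}+o(1)$ by $(B_r)$. Counting the sequences $0\to\mathcal O_C\to V\to V''\to0$ in two ways gives
$$\sum_{V''}\frac{\Phi^\flat(V'')}{|\mathrm{Aut}\,V''|}=\frac{p\,q^{\chi(V)+\chi(V'',\mathcal O_C)}}{|\mathrm{Aut}\,V|}=\frac{p\,q^{(2r-1)\chi(\mathcal O_C)}}{|\mathrm{Aut}\,V|}.$$
The lemma follows by induction. ∎

*Proof of Theorem 3.2.* A sheaf that is locally free along $C$ is given by its double dual and a finite quotient supported in $U$. By [Yo, Theorem 0.4], these quotients have generating function
$$\prod_{a\ge1}\prod_{b=1}^rZ(U,q^{ra-b}t^a).$$
This series and its inverse converge absolutely for $|t|<q^{-r-1}$, uniformly in $C$. At $t=q^{-2r}$ its value is $\prod_{i>r}\zeta_U(i)$. So for bundles $\kappa$ is replaced by $\zeta_U^*(2)\prod_{i=3}^r\zeta_U(i)$, with the same quality of error. Lemma 4.1 supplies the Euler factors along $C$. ∎

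## 6. The sieve at large places

Let $r\ge3$. Call a place *large* if $\deg v>\Delta^{2/5}$, and call a bundle *bad* if it is unstable on a large fibre. The *spread* of a bundle on a curve is $\mu_{\max}-\mu_{\min}$. Put $m=r\lfloor(\log\Delta)^2\rfloor$ and $L=\lfloor\Delta^{1/3}\rfloor$.

### 6.1. Three lemmas

**Lemma 6.1.** *There is a constant $b$ such that the admissible bundles with a large fibre of spread more than $b$ have mass $o(q^\Delta)$.*

*Proof.* Let $Q$ be the last Harder–Narasimhan factor of such a fibre, with kernel $R$. Put $s=\deg(Q^\vee\otimes R)$, so that $s>b$. The bundle $\ker(E\to Q)$ is admissible and has discriminant $\Delta-2s\deg v$. As in Lemma 5.3, it arises from at most $q_v^{s+O(1)}$ bundles $E$. By Lemma 4.3 the mass is $O\big(q^\Delta\sum_v\sum_{s>b}q_v^{O(1)-s}\big)$. ∎

**Lemma 6.2.** *Let $V$ have spread at most $b$, on a smooth curve of genus $g$ over an algebraically closed field. Given $e$ distinct points $y$, consider the upper modifications of $V$ along lines $\ell_y\subset V_y$. If $e$ is large in terms of $r,g,b$, the map from $\prod\mathbb P(V_y)$ to the stack of bundles with fixed determinant is smooth outside codimension $3$.*

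*Proof.* By Serre duality, the cokernel of the differential is dual to the space of $\varphi\in H^0(\mathrm{End}\,V\otimes\omega)$ that preserve every $\ell_y$, modulo scalars. The space $H^0(\mathrm{End}\,V\otimes\omega)$ has bounded dimension. A non-scalar $\varphi$ is scalar at a bounded number of points, so it imposes $e-O(1)$ conditions on the lines. ∎

Fix a place $\infty$ of $B$.

**Lemma 6.3.** *Let $\theta_1,\theta_2,\theta_3$ be forms over $F$ in $A$ variables whose zero locus has codimension $3$. Suppose that $A$ and the degrees are $m^{O(1)}$, and that the heights are $O(\Delta)$. Then some nonzero polynomial $P$ of degree at most $L$ vanishes on this locus, and its coefficients have poles only at $\infty$, of order at most $m^{O(1)}\Delta^{1/3}$.*

*Proof.* After a linear change of height $m^{O(1)}$, the variables are $z_1,\dots,z_{A-3},u_1,u_2,u_3$, and the forms have no nontrivial common zero with $z=0$. Eliminating two of the $u$'s by resultants gives forms $R_i(z,u_i)$ that vanish on the locus. They are monic in $u_i$, of degree $m^{O(1)}$ and of height $m^{O(1)}\Delta$.

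We ask that $P$ reduce to zero modulo $R_1,R_2,R_3$. This is a linear system of height $m^{O(1)}L\Delta$. It has $\binom{L+A}{A}$ unknowns and at most $m^{O(1)}\binom{L+A-3}{A-3}$ equations, so the ratio of equations to unknowns is at most $m^{O(1)}L^{-3}$. Counting dimensions by Riemann–Roch on $B$, which is Siegel's lemma, gives a solution with poles of order $m^{O(1)}\Delta/L^2$. Undoing the linear change adds $m^{O(1)}L$. ∎

### 6.2. Parents and children

Consider smooth curves $Y\in|mH|$ that are separable over $B$. By [Po], with one local transversality condition, there are at least $q^{cm^2}$ of them. Each has degree $e\asymp m$ over $B$ and genus $O(m^2)$, so it is étale over every large place. Point counts as in §5.4 give $\log\vartheta_Y=O(m\log m)$.

Let $E|_Y\to Q$ be a line quotient of index $\iota$. We call $E_1=\ker(E\to Q)$ a *parent* of $E$, and $E$ a *child* of $E_1$. The children of $E_1$ correspond to the line subbundles $Q\subset E_1(Y)|_Y$ of some index $\iota'$. Riemann–Roch gives
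$$\iota+\iota'=-(r-1)K\cdot Y,\qquad\Delta(E_1)=\Delta+\iota-\iota'.\tag{6.1}$$
Fix a possible value $\iota'=m^{7/4}+O(1)$. Since $r\mid m$, a twist of $E_1$ has the same determinant as $E$.

Fix a place $w$ with $\deg w=\lceil\log_q\Delta\rceil$, and put $Y_w=Y\cap S_w$. Let $\Xi$ be the set of rank one direct summands of $E_1(Y)|_{Y_w}$. Then $|\Xi|=q^{O(m^{3/2})}$, and each child determines an element of $\Xi$.

**Proposition 6.4.** *Suppose that $E_1$ has spread at most $b$ on every large fibre and spread $O(m^3)$ on $Y$. Then the bad children of $E_1$ map into a subset of $\Xi$ of density at most $2L/q_w$.*

*Proof.* We first choose three theta functions. By Faltings' criterion [Fa, BH], a bundle $V$ on a curve is semistable if and only if $R\Gamma(\mathcal A\otimes V)=0$ for some nonzero bundle $\mathcal A$. Apply this to the direct sum of a finite Galois stable set of points of $N$, and take the sum of the conjugates of $\mathcal A$. Doing so three times gives $\mathcal A_1,\mathcal A_2,\mathcal A_3$ over $F$ whose theta divisors meet in codimension $3$ in $N$.

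Extend them to $S$; they do not depend on $\Delta$. The unstable locus also has codimension at least $3$. So on every large fibre, the three theta divisors meet in codimension at least $3$ in the stack of bundles with fixed determinant. Their intersection contains all unstable bundles.

Choose a line bundle $\mathcal B$ on $Y$ such that $Q\otimes\mathcal B$ has degree $2g_Y+e\deg w$. Put $\mathcal V=\pi_*(E_1(Y)|_Y\otimes\mathcal B)$. This is a bundle of rank $re$ on $B$, with slopes bounded by $m^{O(1)}$. It therefore has coordinates, valid at all large places, in which its global sections have poles only at $\infty$, of order $m^{O(1)}$.

A point $u$ of the total space of $\mathcal V$ gives a map $\mathcal B^{-1}\to E_1(Y)|_Y$ on a fibre. Pulling back $E_1(Y)$ along it gives an extension $\mathcal E_u$ of $\mathcal B^{-1}$ by $E_1$ on that fibre. The determinant of $R\Gamma(\mathcal A_i\otimes\mathcal E_u)$ is a form $\theta_i(u)$ of degree $O(e)$. It takes values in a line bundle on $B$ of degree
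$$-\chi(\mathcal A_i\otimes E_1)-\chi(\mathcal A_i|_Y\otimes\mathcal B^{-1})=O(\Delta).$$
So $\theta_i$ has height $O(\Delta)$.

By Lemma 6.2, the scheme $\mathcal Z=\{\theta_1=\theta_2=\theta_3=0\}$ has codimension $3$ in the fibre over each large $v$. It is thus flat over $\mathcal O_v$, and its generic fibre has codimension $3$. Let $P$ be given by Lemma 6.3. By flatness, $P$ vanishes on $\mathcal Z$ modulo every large $v$.

Let $Q$ give a child that is unstable at a large place $v$. Take $0\ne u\in H^0(Y,Q\otimes\mathcal B)\subset H^0(B,\mathcal V)$. The zeros of $u$ on $Y$ have degree $O(m^2)$, so none lies over $v$. Hence $\mathcal E_u$ is the fibre of the child at $v$, and $P(u)$ vanishes at $v$. But $P(u)$ has at most $m^{O(1)}\Delta^{1/3}<\deg v$ poles. So $P(u)=0$.

Scale $P$ so that its reduction on the fibre of $\mathcal V$ at $w$ is nonzero. This reduction vanishes on a proportion at most $L/q_w$ of that fibre. The sections $u$ surject onto $(Q\otimes\mathcal B)|_{Y_w}$, so the reduction vanishes at every generator of this summand. At least half of all vectors generate a summand, and the proposition follows. ∎

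### 6.3. The proof of Theorem 3.3

We apply Theorem 3.2 to $q^{O(m^2)}$ curves of size $O(m)$, with weights bounded by $q^{O(m^3)}$. The total error is negligible.

*Almost every bundle has many parents.* Put $p_Y=\vartheta_Yq^\iota$. Then $q^{-2m^{7/4}}\le p_Y\le1$, so $\sum_Yp_Y\to\infty$.

Let $\mathcal F_Y$ be the event that $E|_Y$ has a line quotient of index $\iota$ and has spread at most $m^3$. By Lemma 4.2 and Cauchy–Schwarz, such a quotient exists with probability at least $p_Y/2$. Larger spread forces a line subbundle of index below $-cm^3$, which has probability $O(q^{-cm^3/2})$. So $\mathcal F_Y$ has probability at least $p_Y/3$.

These events are pairwise independent by Lemma 4.1. By Chebyshev's inequality, all semistable bundles outside a set of mass $o(q^\Delta)$ lie in at least $\frac16\sum p_Y$ of them.

It therefore suffices to prove that, uniformly in $Y$, the pairs $(E,Q)$ with $E\in\mathcal F_Y$ semistable and bad have mass $o(q^\Delta p_Y)$. By (6.1) this bound is $o(q^{\Delta(E_1)}\bar\nu)$, where $\bar\nu=\vartheta_Yq^{\iota'}$ is the mean number of children.

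*Few children are bad.* The parents that occur have spread $O(m^3)$ on $Y$, so each has at most $q^{O(m^3)}$ children. Their Harder–Narasimhan slopes on $S$ differ by $O(m)$. By (2.4), the unstable ones have mass $O(q^{\Delta-c\Delta})$, and we may discard them.

By Lemmas 4.4 and 6.1, the semistable parents with a large fibre of spread more than $b$ have mass $o(q^{\Delta(E_1)})$. The number of children has second moment at most $2\bar\nu^2$. By Cauchy–Schwarz these parents contribute $o(q^{\Delta(E_1)}\bar\nu)$.

For any other parent, let $\nu_\xi$ be the number of children over $\xi\in\Xi$. By Proposition 6.4 the number of bad children is at most
$$\frac{2L}{q_w}\,\bar\nu+\sum_{\xi\in\Xi}\Big|\nu_\xi-\frac{\bar\nu}{|\Xi|}\Big|.$$
The first term is $o(\bar\nu)$, since $q_w\ge\Delta$. The second depends only on $E_1|_Y$, and by Lemma 4.2 its mean is at most $(\bar\nu|\Xi|)^{1/2}$. This is also $o(\bar\nu)$, because $\log_q\bar\nu\sim m^{7/4}$ while $\log|\Xi|=O(m^{3/2})$. The theorem follows. ∎
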